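\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\calB}{{\mathcal B}}
\newcommand{\calD}{{\mathcal D}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calF}{{\mathcal F}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calM}{{\mathcal M}}
\newcommand{\calN}{{\mathcal N}}
\newcommand{\calP}{{\mathcal P}}
\newcommand{\calR}{{\mathcal R}}
\newcommand{\calT}{{\mathcal T}}
\newcommand{\calY}{{\mathcal Y}}
\newcommand{\calZ}{{\mathcal Z}}
\newcommand{\bC}{{\mathbf C}}
\newcommand{\bK}{{\mathbf K}}
\newcommand{\bL}{{\mathbf L}}
\newcommand{\bR}{{\mathbf R}}
\newcommand{\bV}{{\mathbf V}}
\newcommand{\bv}{{\mathbf v}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Mod}{\mathrm{Mod}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sech}{sech}
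\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Fast blow-up from smooth data]{Blow-up faster than the pseudo-conformal rate from smooth data for the critical focusing NLS in 2-d.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper concerns the $L^2$-critical focusing Schr\"odinger equation in the plane,
\begin{equation}\label{NLS}
i\partial_t u+\Delta u+|u|^2u=0,\qquad u=u(t,x),\quad x\in\R^2 .
\end{equation}
Mass, angular momentum and the energy $\int(|\nabla u|^2-\frac12|u|^4)$ are conserved, and a Schwartz solution persists as long as $\|\nabla u\|_{L^2}$ stays bounded \cite{Caz}. For every integer $k\ge0$ there are standing waves $e^{it}Q_k(r)e^{\pm ik\theta}$, where $Q_k$ is the positive decaying solution of
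\[
-\Delta_kQ_k+Q_k-Q_k^3=0,\qquad \Delta_k=\partial_r^2+r^{-1}\partial_r-k^2r^{-2},
\]
see \cite{IW}, \cite{Mi}. The function $Q_0$ is the ground state, and the others are called vortices. We shall use two symmetries of \eqref{NLS}.

\medskip
{\bf Scaling:} $\quad u(t,x)\longrightarrow \lambda^{-1}u(\lambda^{-2}t,\lambda^{-1}x)$.

\medskip
{\bf The pseudo-conformal transformation:}
\begin{equation}\label{pc}
u(t,x)\longrightarrow v(t,x)=\frac{1}{T-t}\,e^{-\frac{i|x|^2}{4(T-t)}}\,u\Big(\frac1{T-t},\frac{x}{T-t}\Big).
\end{equation}

The latter turns a standing wave into a solution with $\|\nabla v(t)\|_{L^2}\sim C(T-t)^{-1}$. This is the pseudo-conformal rate. Many more solutions with this rate were found by Merle \cite{Me}, by Bourgain--Wang \cite{BW} and, for the critical equation in 1-d, by Krieger--Schlag \cite{KS}. The stable rate near the ground state is the slower log-log rate of Perelman \cite{Per} and Merle--Rapha\"el \cite{MeRa}; see \cite{SZ} for vortices and \cite{KK} for a log-log bound at arbitrary mass. Rapha\"el \cite{Ra} showed that for mass slightly above that of $Q_0$, a blow-up which is not of log-log type is at least as fast as the pseudo-conformal one. Very little is known about how fast blow-up can be. As far as we know, the fastest rate obtained for \eqref{NLS}, even with data merely in $H^1$, is the following.

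\begin{theorem}[Martel--Rapha\"el \cite{MaRa}]
For every $K\ge2$ there is a solution of \eqref{NLS} in $H^1\cap L^2(|x|^2dx)$, made of $K$ ground states at the vertices of a regular polygon, with $\|\nabla u(t)\|_{L^2}\sim C\log t$ as $t\to\infty$. Its image under \eqref{pc} satisfies
\[
\|\nabla v(t)\|_{L^2}\sim C\,\frac{|\log(T-t)|}{T-t}.
\]
\end{theorem}

The gain is logarithmic because the bubbles interact through exponentially small tails. Chen \cite{Ch} recently obtained logarithmic growth on the torus from a similar interaction. For other critical equations whole families of power rates are known, notably for wave maps \cite{KST} and the critical gKdV equation \cite{MMR3}. Martel and Rapha\"el point out that such constructions seemed out of reach for \eqref{NLS}, and the problem of the possible rates is raised again in \cite{MP}. Moreover, the rates in \cite{KST} and \cite{MMR3} are tied to limited smoothness or slow decay of the data. For gKdV near the soliton they disappear once the data decay \cite{MMR1}. One is led to the following

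\begin{question}\label{Q}
Can a solution of \eqref{NLS} blow up faster than the pseudo-conformal rate by a power of $T-t$, or grow like a power of $t$ in $H^1$? Can this happen for smooth, rapidly decaying data?
\end{question}

We answer both parts affirmatively. For an integer $m\ge2$ put
\begin{equation}\label{charges}
n=\lceil 5m/6\rceil,\qquad \delta=\frac1{m-1},\qquad \Phi_1=Q_m(r)e^{im\theta},\qquad \Phi_2=Q_n(r)e^{-in\theta}.
\end{equation}

\begin{theorem}\label{Main}
For every sufficiently large integer $m$ the following hold, with suitable constants $c,C,C'>0$.

(a) There is $u_0\in C_c^\infty(\R^2)$ whose solution of \eqref{NLS} exists for all $t\ge0$ and satisfies
\[
\|\nabla u(t)\|_{L^2}=(C+o(1))\,t^{\frac1{m-1}}\qquad\text{as }t\to\infty .
\]
More precisely, with $\lambda(t)=ct^{-\frac1{m-1}}$, real phases $\gamma_j(t)$ and some $u_+\in L^2$,
\[
\Big\|u(t)-e^{i\gamma_1(t)}\Phi_1-\frac{e^{i\gamma_2(t)}}{\lambda(t)}\Phi_2\Big(\frac{\cdot}{\lambda(t)}\Big)-e^{it\Delta}u_+\Big\|_{L^2}\longrightarrow0 .
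\]

(b) There is $v_0\in C_c^\infty(\R^2)$ whose solution blows up at a finite time $T$, with
\[
\|\nabla v(t)\|_{L^2}=(C'+o(1))\,(T-t)^{-\frac m{m-1}}\qquad\text{as }t\to T .
\]
\end{theorem}

{\bf Remark:} The exponents are quantized by the charge of the outer vortex, and no tail or singularity of the data is involved. The proof uses no spectral hypothesis and no numerical computation. On the other hand, the mass is large, and we obtain no information about data with mass close to that of $Q_0$.

\medskip
The proof has four stages.

\medskip
{\bf Stage A: Finding an attractive interaction.}
We place the vortex $\Phi_2$, at a small scale $\lambda$, in the core of $\Phi_1$. As $\Phi_1$ vanishes there to order $m$, the interaction energy is a power of $\lambda$, namely a positive multiple of $-\Gamma\lambda^{2m}$. If $\Gamma>0$, motion with zero energy obeys $\dot\lambda=-c\lambda^m$, which gives $\lambda\sim c't^{-\delta}$. An energy balance of this kind is familiar from energy-critical two-bubbles, see Jendrej \cite{Je}. The sign of $\Gamma$ is not automatic, since $\Gamma$ involves the inverse of an indefinite operator. We determine it, along with the instabilities of both vortices, from Mizumachi's theorem \cite{Mi} that a vortex of large charge is close to a ring-shaped 1-d soliton. This is where the ratio $5/6$ and the opposite signs of the charges are used.

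\medskip
{\bf Stage B: Proving decay of the radiation.}
Multi-bubbles are usually obtained by solving backwards from $t=\infty$. Here one expects the two vortices to radiate with amplitude about $t^{-2}$. Solving backwards would place these waves in the data, as a slowly decaying tail. We therefore solve forwards in time. As in \cite{KS}, we work on the global side of \eqref{pc}, and we propagate a local decay estimate together with norms built from $x+2it\nabla$. A rotational symmetry removes all low angular momenta, which makes free waves leave the origin quickly.

\medskip
{\bf Stage C: Controlling the discrete modes and the scales.}
The vortices may have internal modes, embedded eigenvalues and eigenvalues at the thresholds. We allow all of these and treat them by a normal form. Resonances are detuned by $\lambda^2$, which is much larger than $1/t$. The law for $\lambda$ is read off from truncated conservation laws.

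\medskip
{\bf Stage D: Choosing the data.}
Finitely many quantities remain uncontrolled. We select their initial values by a degree argument, in the manner of \cite{CMM}. This argument tolerates small changes of the data, which can therefore be taken in $C_c^\infty$.

\section{Linear theory for the two vortices.}

Put $m_1=m$, $m_2=-n$. Let $X\subset L^2(\R^2)$ consist of the functions whose angular modes $e^{i\ell\theta}$ have
\[
\ell\in m+(m+n){\mathbb Z}=\{\ldots,\,-m-2n,\,-n,\,m,\,2m+n,\ldots\}.
\]
This space is the fixed set of a rotation combined with a phase shift, so it is preserved by \eqref{NLS}. It contains $\Phi_1$ and $\Phi_2$, and all its modes satisfy $|\ell|\ge n$. We write $\|\cdot\|$ for the $L^2$ norm, $(f,g)=\re\int f\bar g$, and
\[
\Lambda=1+x\cdot\nabla,\qquad J=x+2it\nabla,\qquad \varrho=\la x\ra^{-10},\qquad \varrho_\lambda=\lambda^{-1}\varrho(\cdot/\lambda),
\]
\[
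\|f\|_-=\|\varrho f\|_{H^2},\qquad \|f\|_+=\|\varrho^{-1}f\|_{H^2},\qquad \calD F(t)=\int_{-\infty}^te^{i(t-t')\Delta}F(t')\,dt'.
\]
Functions given on a time interval are extended by zero. Constants may depend on $m$, except in Subsection \ref{ring}.

\subsection{Free waves with large angular momentum.}

\begin{lemma}\label{free}
On functions without modes $|\ell|<20$ one has
\begin{align}
\|f\|_-&\lesssim t^{-2}\|J^2f\|, &&t\ge1,\label{rellich}\\
\|\varrho e^{it\Delta}\varrho f\|_{H^k}&\lesssim\la t\ra^{-10}\|f\|_{H^k}, &&k=0,1,2,\label{kernel}\\
\|\varrho\calD\varrho F\|_{L^2_tH^{k+1}}&\lesssim\|F\|_{L^2_tH^k}, &&k=0,1,\label{smooth}\\
\|\varrho_\lambda\calD\varrho F\|_{L^2_{t,x}}+\|\varrho\calD\varrho_\lambda F\|_{L^2_{t,x}}&\lesssim\lambda^{1/2}\|F\|_{L^2_{t,x}}, &&0<\lambda\le1.\label{cross}
\end{align}
\end{lemma}

\begin{proof}
If $f$ has no mode $\ell=0$, the Poincar\'e inequality on circles gives
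\begin{equation}\label{hardy}
\|wf\|\le\|rw\nabla f\|\qquad\text{for every radial weight }w .
\end{equation}
A derivative shifts modes by $\pm1$, so we may iterate and obtain $\|r^{-k}f\|\le\|\nabla^kf\|$ for $k\le10$. Apply this to $\tilde f=e^{-i|x|^2/4t}f$, for which $\|\nabla^k\tilde f\|=|2t|^{-k}\|J^kf\|$. This gives \eqref{rellich}. Since $Je^{it\Delta}=e^{it\Delta}x$, it also gives \eqref{kernel} for $k=0$. The cases $k=1,2$ follow by differentiating.

Next we use the smoothing estimate of Kenig--Ponce--Vega \cite{KPV},
\[
\sup_{x_1}\|\partial_{x_1}\calD F\|_{L^2_{t,x_2}}\lesssim\int\|F\|_{L^2_{t,x_2}}\,dx_1 .
\]
(After a Fourier transform in $t$ and $x_2$, it expresses that the kernel of $\partial_{x_1}(\partial_{x_1}^2+\zeta)^{-1}$ is bounded by $\frac12$.) With its analogue in $x_2$ it yields
\[
\iint_{|x|<R}|\nabla\calD\varrho F|^2\,dx\,dt\lesssim R\,\|F\|_{L^2_{t,x}}^2\qquad\text{for all }R>0 .
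\]
By \eqref{hardy}, the norm of $\varrho_\lambda\calD\varrho$ is thus at most a constant times
\[
\sum_{R\text{ dyadic}}(R/\lambda)\la R/\lambda\ra^{-10}R^{1/2}\lesssim\lambda^{1/2}.
\]
Duality and time reversal complete \eqref{cross}. The same two bounds with $\lambda=1$, applied also to first derivatives, give \eqref{smooth}.
\end{proof}

\subsection{Vortices of large charge.}\label{ring}

The linearization at $e^{is}\Phi_j$ is $\partial_sf=\calA_jf$, where
\[
\calA_j=-i\calL_j,\qquad \calL_jf=-\Delta f+f-2|\Phi_j|^2f-\Phi_j^2\bar f .
\]
On the complexification $X\times\bar X$, with $f$ represented by $(f,\bar f)$, the operators $\calL_j$ and $i\calA_j$ become
\[
\bL=-\Delta+1-\bV,\qquad \calH=\sigma_3\bL,\qquad
\bV=\begin{pmatrix}2|\Phi_j|^2&\Phi_j^2\\ \bar\Phi_j^2&2|\Phi_j|^2\end{pmatrix},\quad \sigma_3=\diag(1,-1).
\]
They preserve each {\it sector} $(\ell,\ell')$, $\ell+\ell'=2m_j$, formed by the vectors $(f(r)e^{i\ell\theta},g(r)e^{-i\ell'\theta})$. We call the integer $|\ell-m_j|/(m+n)$ the {\it level} of the sector. With $Q=Q_{|m_j|}$, the restriction of $\bL$ to a sector is the case $a=a'=1$ of
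\begin{equation}\label{sector}
\diag(-\Delta_\ell+a,\,-\Delta_{\ell'}+a')-Q^2\bC,\qquad \bC=\begin{pmatrix}2&1\\1&2\end{pmatrix}.
\end{equation}
The eigenvalue equation $\calH\psi=\zeta\psi$ corresponds to $a=1-\zeta$, $a'=1+\zeta$. The Birman--Schwinger operator of \eqref{sector} is
\[
\bC^{-1}-\bK,\qquad \bK=\diag(K_{\ell,a},K_{\ell',a'}),\qquad K_{\ell,a}=Q(-\Delta_\ell+a)^{-1}Q .
\]
For $a,a'>0$ it has the same nullity and the same index (number of negative eigenvalues) as \eqref{sector}.

We quote the case $p=3$, $\omega=1$ of \cite[Theorem 1]{Mi}.

\begin{theorem}[Mizumachi]\label{miz}
Let $R=\sqrt2\,k$, $\xi=\sqrt{3/2}\,(r-R)$ and $S=\sech\xi$. Then $\|Q_k-\sqrt3\,S\|_{L^\infty}=O(1/k)$ as $k\to\infty$.
\end{theorem}

Identify a radial function $f$ with $\sqrt{r/R}\,f$, regarded as a function of $\xi$ and extended by zero. This is a multiple of an isometry into $L^2(\R)$. The image $w$ of $Q=Q_k$ satisfies $\partial_r^2w=(1+(k^2-\frac14)r^{-2}-Q^2)w$. By Theorem \ref{miz} the right side is at least $0.81w$ for $|r-R|\ge C$. The maximum principle gives
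\begin{equation}\label{wdecay}
0\le w\le Ce^{-0.9|r-R|}\qquad\text{uniformly for large }k .
\end{equation}

\begin{lemma}\label{conv}
Let $k\to\infty$ and $\ell/k\to\tau\ne0$. Then in operator norm
\[
K_{\ell,a}\longrightarrow 2S(-\partial_\xi^2+\alpha)^{-1}S,\qquad \alpha=\tfrac23a+\tfrac13\tau^2,
\]
for $a=0$, and locally uniformly for $a\in{\mathbb C}\setminus(-\infty,0]$.
\end{lemma}

\begin{proof}
Let $a\ge0$. The Green function of $-\Delta_\ell+a$ with respect to $r\,dr$ satisfies $0<G(r,r')\le\frac1{2|\ell|}(r_</r_>)^{|\ell|}$, where $r_<$, $r_>$ are the smaller and the larger of $r,r'$. So $RG$ is uniformly bounded. By its differential equation it converges, for bounded $r-R$ and $r'-R$, to the unique bounded fundamental solution of $-\partial_r^2+a+\tau^2/2$. The kernel of $K_{\ell,a}$ with respect to $dr$ is $w(r)RG(r,r')w(r')$, and by \eqref{wdecay} it converges in $L^2$. For complex $a$ the operators are analytic and locally uniformly bounded, so Vitali's theorem applies.
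\end{proof}

The limit of $\bC^{-1}-\bK$ is therefore the Birman--Schwinger operator $\bC^{-1}-\bK_{\alpha,\beta}$ of
\[
\bL_{\alpha,\beta}=\diag(-\partial_\xi^2+\alpha,\,-\partial_\xi^2+\beta)-2S^2\bC .
\]
As $m\to\infty$ we meet the following values.
\begin{equation}\label{table}
\begin{array}{c|c|c|c|c}
j&\text{level}&(\ell,\ell')&(a,a')&(\alpha,\beta)\\ \hline
1&1&(-n,\,2m+n)&(1,1)&(97/108,\ 361/108)\\
2&1&(m,\,-m-2n)&(1,1)&(86/75,\ 306/75)\\
1&2&(-m-2n,\,3m+2n)&(1,1)&(328/108,\ 856/108)\\
2&2&(2m+n,\,-2m-3n)&(1,1)&(339/75,\ 779/75)\\
2&0&(-n,\,-n)&(0,2)&(1/3,\ 5/3)\\
2&1&(m,\,-m-2n)&(0,2)&(12/25,\ 356/75)
\end{array}
\end{equation}

\begin{lemma}\label{model}
(i) $\bL_{\alpha,\beta}$ is positive definite if $\alpha>3$, $\beta>7$.

(ii) It is invertible and of index one if $\frac{12}{25}\le\alpha<2$, $\beta>4$, and also if $\frac23\le\alpha<2$, $\beta>\frac{13}4$.

(iii) $\bL_{1/3,5/3}$ is invertible.

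(iv) If $2<\alpha+\beta<8$, then $\sigma_3\bL_{\alpha,\beta}$ has a non-real eigenvalue.

(v) For $(\alpha,\beta)=(\frac{12}{25},\frac{356}{75})$ and $\bv_\infty=(Se^{\sqrt\alpha\,\xi},0)$ one has
\[
\big(\bv_\infty,(\bC^{-1}-\bK_{\alpha,\beta})^{-1}\bv_\infty\big)>0 .
\]
\end{lemma}

\begin{proof}
The eigenvalues of $-\partial^2-\nu(\nu+1)S^2$ are $-(\nu-k)^2$ for the integers $0\le k<\nu$, with parity $(-1)^k$.

(i) On $f+g$ and $f-g$ the potential acts as $-6S^2$ and $-2S^2$, with lowest eigenvalues $-4$ and $-1$. So the quadratic form at a real pair $(f,g)$ is at least
\[
\int(\alpha-\tfrac52)f^2+(\beta-\tfrac52)g^2-3fg ,
\]
and $(\alpha-\frac52)(\beta-\frac52)>\frac94$.

(ii) There is a negative direction $(f,0)$, since $-\partial^2-4S^2$ has an eigenvalue below $-2$. On the other hand, for every $\epsilon>0$,
\[
\bL_{\alpha,\beta}\ge\diag\big(-\partial^2+\alpha-(4+\epsilon)S^2,\ -\partial^2+\beta-(4+4/\epsilon)S^2\big).
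\]
On even functions take $\epsilon=4$. The second even eigenvalue of $-\partial^2-8S^2$ exceeds $-0.14$, and $-\partial^2-5S^2>-3.21$. So the form is coercive on an even subspace of codimension one. On odd functions take $\epsilon=\frac12$ in the first case, and use $-\partial^2-\frac92S^2>-0.47$ and $-\partial^2-12S^2\ge-4$. Take $\epsilon=1$ in the second case, and use $-\partial^2-5S^2>-0.63$ and $-\partial^2-8S^2>-1.89$. In both cases the form is coercive on all odd functions.

(iii) One checks that $e^{\kappa\xi}((\kappa-\tanh\xi)^2,-S^2)$ is annihilated by $\bL_{\kappa^2,2-\kappa^2}$; these are Kaup's solutions \cite{Kau}. Take $\kappa=\pm\sqrt{1/3}$, and also $\kappa=\pm\sqrt{5/3}$ with the components interchanged. The four solutions have distinct exponential rates, each valid at both ends of the line. Hence no nontrivial combination lies in $L^2$.

(iv) Let $c=\frac12(\alpha+\beta)\in(1,4)$. Then $\sigma_3\bL_{\alpha,\beta}=\sigma_3\bL_{c,c}+\frac12(\alpha-\beta)$. The eigenvalue problem for $\sigma_3\bL_{c,c}$ reduces to $l_-l_+\phi=\zeta^2\phi$, where $l_\pm=-\partial^2+c-(4\pm2)S^2$. Now $l_-$ is positive definite and $l_+$ has index one. So $l_-^{1/2}l_+l_-^{1/2}$ has a negative eigenvalue. (This is the transverse instability of \cite{ZR}.)

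(v) Let $\bC_\sigma=I+\sigma(\bC-I)$ for $0\le\sigma\le1$. The operator $\bC_\sigma^{-1}-\bK_{\alpha,\beta}$ is nonincreasing in $\sigma$. It is invertible and of index one at $\sigma=1$ by (ii), and at $\sigma=0$ because $0<\alpha<1<\beta$. So it is invertible throughout. Put $\psi_\sigma=(\bC_\sigma^{-1}-\bK_{\alpha,\beta})^{-1}\bv_\infty$. Then
\[
\partial_\sigma(\bv_\infty,\psi_\sigma)=\big((\bC-I)\bC_\sigma^{-1}\psi_\sigma,\bC_\sigma^{-1}\psi_\sigma\big)\ge0 .
\]
Let $\kappa=\sqrt\alpha$ and $f_0=e^{\kappa\xi}(\kappa-\tanh\xi)/(\kappa-1)$. Then $(-\partial^2+\alpha)f_0=2S^2f_0$ and $f_0-e^{\kappa\xi}\in H^2$. Hence $\psi_0=(Sf_0,0)$, and the derivative above is strictly positive at $\sigma=0$. Finally,
\[
(\bv_\infty,\psi_0)=\frac1{2(\kappa-1)}\int\partial_\xi(S^2e^{2\kappa\xi})\,d\xi=0 .\qedhere
\]
\end{proof}

On level $0$, the operator $\calL_j$ splits into
\[
L_+=-\Delta_{m_j}+1-3Q^2,\qquad L_-=-\Delta_{m_j}+1-Q^2,
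\]
with the usual relations $L_-Q=0$, $L_+\Lambda Q=-2Q$, $L_-(r^2Q)=-4\Lambda Q$, cf.\ \cite{We}. Since $Q>0$, we have $L_-\ge0$, with kernel spanned by $Q$.

\begin{proposition}\label{spec}
For large $m$ and $j=1,2$ the following hold.

(a) $L_+$ is invertible and has index one.

(b) In a sector of level $1$, $\bL$ is invertible and has index one, and $\calH$ has a pair of non-real eigenvalues $\zeta,\bar\zeta$. On all higher levels $\bL$ is positive definite.

(c) For $j=2$ and $(a,a')=(0,2)$, the operator $\bC^{-1}-\bK$ is invertible in the sectors $(-n,-n)$ and $(m,-m-2n)$. In the latter,
\[
\Gamma:=\big(\bv,(\bC^{-1}-\bK)^{-1}\bv\big)>0,\qquad \bv=(r^mQ_n,0).
\]
\end{proposition}

\begin{proof}
The claims on index and invertibility in (b), (c) follow from \eqref{table} and Lemmas \ref{conv} and \ref{model}. Beyond level $2$ both $|\ell|$ and $|\ell'|$ increase, so positivity persists.

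On level $1$, take $a=1-\zeta$, $a'=1+\zeta$ with $\im\zeta>0$. The limit of $\bC^{-1}-\bK$ is an analytic Fredholm family, invertible for large $\im\zeta$. By Lemma \ref{model}(iv) it fails to be invertible at some point, which is then isolated. If the approximating operators were invertible on a small closed disc about that point, the maximum principle would bound their inverses uniformly. This is impossible. So $\calH$ has a non-real eigenvalue, and its conjugate is one as well because \eqref{sector} has real coefficients.

Since $(r/R)^m\le e^{m(r-R)/R}$ and $m/R<0.85$ for $R=\sqrt2\,n$, the bound \eqref{wdecay} shows that $R^{-m}\bv\to\sqrt3\,\bv_\infty$ in $L^2(\R)$. Thus $\Gamma>0$ by Lemma \ref{model}(v).

For (a), put $L_0=-\Delta_{m_j}+1$ and $K=QL_0^{-1}Q$. The limiting operator $l=-\partial^2+1-6S^2$ has index one and kernel spanned by $S'$. So $1-3K$ has one uniformly negative eigenvalue and one simple eigenvalue $\mu=o(1)$, and the rest of its spectrum is uniformly positive. We must show $\mu>0$. Let $\psi=-\frac12Q\Lambda Q$ and $\phi=QL_0^{-1}Q$. The relations $L_+\Lambda Q=-2Q$ and $(\Lambda Q,Q)=0$ read
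\[
(1-3K)\psi=\phi,\qquad (L_0^{-1}Q,Q)+3(\psi,\phi)=0 .
\]
Split $\psi$ and $\phi$ into parts parallel and orthogonal to the eigenvector for $\mu$. Then
\[
-3\mu\|\psi_\parallel\|^2=(L_0^{-1}Q,Q)+3\big((1-3K)^{-1}\phi_\perp,\phi_\perp\big).
\]
In $L^2(\R)$ the right side converges, by the proof of Lemma \ref{conv}. The limit of $\phi$ is even, hence orthogonal to the limiting eigenvector $SS'$. So the limit of the right side is a positive multiple of
\[
(l^{-1}S,S)=-\tfrac12(S+\xi S',S)=-\tfrac14\|S\|^2<0 .
\]
Therefore $\mu>0$.
\end{proof}

\subsection{The discrete subspace and local smoothing.}

Write $y$ for the variable of $\Phi_j$. Let $\Omega(f,g)=(if,g)$, and put
\[
c_j=\||y|\Phi_j\|^2,\qquad \Xi_j=L_+^{-1}(r^2Q)\,e^{im_j\theta},\qquad
\calZ_j^0=\mathrm{span}_\R\{i\Phi_j,\ \Lambda\Phi_j,\ i|y|^2\Phi_j,\ \Xi_j\}.
\]
This space is invariant under $\calA_j$. The form $\Omega$ is nondegenerate on it, because
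\begin{equation}\label{pair}
(\Phi_j,\Lambda\Phi_j)=0,\qquad(|y|^2\Phi_j,\Lambda\Phi_j)=-c_j,\qquad(\Phi_j,\Xi_j)=\tfrac12c_j .
\end{equation}

\begin{proposition}\label{disc}
There is a finite-dimensional real subspace
\[
\calZ_j=\calZ_j^0\oplus\calZ_j^s\oplus\calZ_j^u\oplus\calZ_j^c\subset X
\]
with $\calA_j$-invariant summands, on which $\Omega$ is nondegenerate and in which $\calZ_j^0$ is $\Omega$-orthogonal to the other summands. It has the following properties, where $\Pi_j$ is the $\Omega$-orthogonal projection onto $\calZ_j$.

(a) For suitable Euclidean structures and some $\mu>0$, $\la\calA_jz,z\ra$ equals $-\mu|z|^2$ on $\calZ^s_j$, $\mu|z|^2$ on $\calZ^u_j$, and $0$ on $\calZ_j^c$. Moreover $\calA_j$ is invertible on $\calZ^c_j$.

(b) The elements of $\calZ_j$ are smooth. They and their derivatives are $O(|y|^{-n})$ at infinity if $j=1$, and $O(|y|^{-2m})$ if $j=2$.

(c) Let $(i\partial_s-\calL_j)f=F$ in $X$ on a bounded interval $I$, with $f=0$ at its left end. Then, uniformly in $I$,
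\[
\|\varrho f\|_{L^2(I\times\R^2)}\lesssim\|\varrho^{-1}F\|_{L^2(I\times\R^2)}+\|\Pi_jf\|_{L^2(I)} .
\]
\end{proposition}

\begin{proof}
We drop the index $j$.

{\it Step 1: removing the negative directions.} If a nondegenerate Hermitian form has index one and $\psi\neq0$ is isotropic, then the form is nonnegative on the orthogonal space of $\psi$, and vanishes there only on multiples of $\psi$. Apply this to $L_+$ and $\Lambda Q$. By \eqref{pair}, $L_+$ is positive on $\{Q,r^2Q\}^\perp$ and $L_-$ is positive on $\{L_+^{-1}r^2Q\}^\perp$. So on level $0$, $\calL$ is positive on the $\Omega$-complement of $\calZ^0$.

In a sector of level $1$ let $\psi_\pm$ be eigenvectors for $\zeta,\bar\zeta$. They are isotropic for $\bL$, since $\la\bL\psi_+,\psi_+\ra=\zeta\la\sigma_3\psi_+,\psi_+\ra$ and both brackets are real. By the same fact they are not $\bL$-orthogonal to each other, and $\bL$ is positive on their common orthogonal space. These vectors and their conjugates in the opposite sector give two real planes $\calZ^s$, $\calZ^u$ of Schwartz functions, which satisfy (a) with $\mu=|\im\zeta|$.

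Let $\calY$ be the $\Omega$-complement of $\calZ^0\oplus\calZ^s\oplus\calZ^u$ in $X\cap H^1$. The form $(\calL f,f)$ is positive on $\calY$. It is a compact perturbation of $\|f\|_{H^1}^2$, so it is coercive there. The group $e^{s\calA}$ preserves $\calY$ and this form. Hence $\calH$ is self-adjoint and injective on the complexification of $\calY$, with the inner product given by $\bL$. Let $\calZ^c$ consist of the real points in the span of its eigenvectors.

{\it Step 2: decay.} Let
\[
\bR(\zeta)=\diag\big((-\Delta+1-\zeta)^{-1},(-\Delta+1+\zeta)^{-1}\big).
\]
By \eqref{kernel} and the Laplace transform, $\varrho\bR(\zeta)\varrho$ extends to a norm continuous family of compact operators on each closed half plane $\pm\im\zeta\ge0$. It tends to zero at infinity, and $\varrho\bR(\zeta)^2\varrho$ is uniformly bounded. Suppose that $\zeta\in\R$, $\varrho\psi\in L^2$, and for one choice of sign
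\begin{equation}\label{LS}
\psi=\bR(\zeta\pm i0)\bV\psi .
\end{equation}
By symmetry we may assume $\zeta\ge0$. Elliptic regularity shows that $\bV\psi=(F_1,F_2)$ is Schwartz. So is $\psi_2$, and so is $\psi_1$ if $\zeta<1$. If $\zeta>1$, the identity $\im\la\bV\psi,\psi\ra=0$ forces $\hat F_1$ to vanish on the circle of radius $\sqrt{\zeta-1}$, and again $\psi_1$ is Schwartz. If $\zeta=1$, then $\psi_1=(-\Delta)^{-1}F_1$. When $F_1$ has only modes $|\ell|\ge\ell_0$, its moments of order less than $\ell_0$ vanish, so $\psi_1$ and its derivatives are $O(|y|^{-\ell_0})$. One may always take $\ell_0=n$. For $j=2$, Proposition \ref{spec}(c) excludes the modes $\ell=-n$ and $\ell=m$, and one may take $\ell_0=2m$. Thus every solution of \eqref{LS} satisfies $\calH\psi=\zeta\psi$ and has the decay stated in (b).

{\it Step 3: $\calZ^c$ is finite-dimensional.} If $\psi\in H^1$ is an eigenvector with real eigenvalue $\zeta$, then $\bR(\zeta\pm i\epsilon)\bV\psi\to\psi$ in $L^2$, as $-\Delta$ has no eigenvalues. So \eqref{LS} holds, and $|\zeta|$ is bounded by a constant. Furthermore
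\[
\|\psi\|^2=\lim_{\epsilon\to0}\la\bR(\zeta+i\epsilon)^2\bV\psi,\bV\psi\ra\lesssim\|\varrho\psi\|^2 .
\]
The equation now gives $\|\psi\|_{H^1}\lesssim\|\varrho\psi\|$ uniformly. By Rellich's theorem there is no infinite $\bL$-orthonormal sequence of eigenvectors. On $\calZ^c$ we use $|z|^2=(\calL z,z)=\Omega(\calA z,z)$, which also shows that $\Omega$ is nondegenerate there.

{\it Step 4: proof of (c).} By Plancherel's theorem in $s$, as in \cite{Ka}, it suffices to bound $\varrho(\calH-\zeta)^{-1}(1-\Pi)\varrho$ uniformly for non-real $\zeta$. If this fails, there are $\psi_k$ and $\zeta_k$ with
\[
\Pi\psi_k=0,\qquad\|\varrho\psi_k\|=1,\qquad\|\varrho^{-1}(\calH-\zeta_k)\psi_k\|\to0 .
\]
Then $\varrho\psi_k-\varrho\bR(\zeta_k)\bV\psi_k\to0$ in $L^2$. So the $\zeta_k$ are bounded, and along a subsequence $\zeta_k\to\zeta$ and $\varrho\psi_k\to\varrho\psi\neq0$. The limit $\psi$ is an $H^1$ eigenvector; for real $\zeta$ this is Step 2. It also satisfies $\Pi\psi=0$. This contradicts the definition of $\calZ^c$.
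\end{proof}

\section{Deriving the equations.}

Let $c_0=\lim_{r\to0}r^{-m}Q_m(r)>0$, and set
\[
c_*=2c_0\sqrt{\Gamma/c_2},\qquad \lambda_*(t)=((m-1)c_*t)^{-\delta},\qquad\text{so that}\quad\dot\lambda_*=-c_*\lambda_*^m .
\]
We use parameters $p=(\lambda_j,\gamma_j,b_j)_{j=1,2}$ in the set
\[
\calP_t:\qquad \tfrac12\le\lambda_1\le2,\qquad\tfrac12\le\lambda_2/\lambda_*(t)\le2,\qquad|b_j|\le t^{-1},
\]
where $t$ is large. We write $\omega_j=\lambda_j^{-2}$ and $j'=3-j$.

The symbol $O(t^{-a+})$ denotes a quantity bounded by $C_mt^{-a+C\delta}$, where {\it $C$ is an absolute constant}. Thus a fixed power of $\lambda_2^{-1}$ is $O(t^{0+})$, whereas $\lambda_2^m\lesssim t^{-1}$ and $\lambda_2^n\lesssim t^{-5/6}$. Only finitely many constants $C$ occur, and we fix $m$ so large that $C\delta<10^{-3}$ for all of them. For explicit functions of $(p,x)$ the symbol refers to the norm $\|\varrho^{-5}\cdot\|_{H^2}$, unless stated otherwise. Since $H^2$ is an algebra, this norm controls multiplication from $\|\cdot\|_-$ to $\|\cdot\|_+$.

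\subsection{The ansatz I; the two-vortex profile.}

Define
\[
\calT_jf(x)=\lambda_j^{-1}e^{i\gamma_j-ib_j|y|^2/4}f(y),\quad y=\frac x{\lambda_j},\qquad U_j=\calT_j\Phi_j,\qquad V_jf=2|U_j|^2f+U_j^2\bar f .
\]
For time-dependent parameters, direct computation gives
\begin{equation}\label{conj}
(i\partial_t+\Delta)\calT_jf=\omega_j\calT_j(i\lambda_j^2\partial_t+\Delta-1+\calM_j)f,
\end{equation}
\[
\calM_j=-(\lambda_j^2\dot\gamma_j-1)-i(\lambda_j\dot\lambda_j+b_j)\Big(\Lambda-\frac{ib_j}2|y|^2\Big)+(\lambda_j^2\dot b_j+b_j^2)\frac{|y|^2}4 .
\]
We put
\[
\Mod=\sum_j\big(|\lambda_j^2\dot\gamma_j-1|+|\lambda_j\dot\lambda_j+b_j|+|\lambda_j^2\dot b_j+b_j^2|\big).
\]
Smooth elements of $X$ vanish to order $n$ at the origin, and $\Phi_1$ vanishes to order $m$. With Proposition \ref{disc}(b) this gives, for $e_j\in\calZ_j$ of bounded size,
\begin{equation}\label{overlap}
\calT_1e_1\cdot\calT_2e_2=O(t^{-5/6+}),\qquad U_1\,\calT_2e_2=O(t^{-1+}),\qquad U_1^2\,\calT_2e_2=O(t^{-2+}).
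\end{equation}
Any factor may be conjugated here, and the choice $e_j=i\Phi_j$ is allowed.

A superscript $0$ indicates that $b_1=b_2=0$. Thus $U_j^0=q_j(r)e^{i\vartheta_j}$, with $q_j=|U_j|$ and $\vartheta_j=m_j\theta+\gamma_j$. The main interaction term $V_2U_1$ is $O(t^{-1+})$. We remove it by the correction
\[
W=W_1+W_2=f(r)e^{i\vartheta_1}+g(r)e^{i(2\vartheta_2-\vartheta_1)},
\]
where $f$ and $g$ solve
\begin{equation}\label{fg}
\begin{split}
(-\Delta_m+\omega_1-3q_1^2)f&=q_2^2\,(2q_1+2f+g),\\
(-\Delta_{m+2n}+2\omega_2-\omega_1)g&=q_2^2\,(q_1+f+2g).
\end{split}
\end{equation}

\begin{lemma}\label{W}
For large $t$ and $p\in\calP_t$, the system \eqref{fg} has a unique solution with $W\in H^2$. It is real and depends smoothly on $\lambda_1,\lambda_2$. Pointwise,
\begin{equation}\label{Wbound}
e^{|x|/4}|W_1|+e^{|x|/2\lambda_2}|W_2|=O(t^{-1+}),\qquad |x|^m|W|=O(t^{-2+}).
\end{equation}
The first bound also holds for derivatives of $W_1,W_2$ of order at most $6$ in $(x,\lambda_1,\lambda_2)$. As $t\to\infty$,
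\begin{equation}\label{interaction}
\calE:=\int q_2^2q_1(2q_1+2f+g)\,dx=(c_0^2\Gamma+o(1))\,\lambda_2^{2m}\lambda_1^{-2m-2}.
\end{equation}
\end{lemma}

\begin{proof}
Call the operators on the left of \eqref{fg} $L$ and $L'$. Both are invertible, the first by Proposition \ref{spec}(a). In terms of $\psi=q_2\bC(q_1+f,g)$, the system reads
\[
(\bC^{-1}-\tilde\bK)\psi=(q_1q_2,0),\qquad\tilde\bK=\diag(q_2L^{-1}q_2,\ q_2L'^{-1}q_2),
\]
and $\calE=(q_1q_2,\psi_1)$. By scaling we may take $\lambda_1=1$, $\lambda_2=\lambda\to0$. With $G=(-\Delta_m+1)^{-1}$ we have
\[
L^{-1}-G=G(3q_1^2+9q_1^2L^{-1}q_1^2)G,\qquad\|q_2G\|\le\|r^2q_2\|_{L^\infty}\|r^{-2}G\|\lesssim\lambda .
\]
After the unitary dilation $x=\lambda y$, therefore,
\[
\tilde\bK=\diag(K_{m,\lambda^2},K_{m+2n,2-\lambda^2})+O(\lambda^2).
\]
By dominated convergence of the kernels, this tends to the operator $\bK$ of Proposition \ref{spec}(c). The right side $(q_1q_2,0)$ becomes $(Q_m(\lambda y)Q_n(y),0)=c_0\lambda^m(\bv+o(1))$ in $L^2$. This proves solvability and \eqref{interaction}.

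It also shows that $\diag(L,L')-q_2^2\bC$ has an inverse of norm $O(t^{0+})$ on $L^2$. The source $q_2^2q_1$ and its $\lambda$-derivatives are $O(t^{-1+})$. Differentiation of \eqref{fg} and elliptic regularity give the same bound for $W_1,W_2$ and their derivatives, at first without weights. The exponential weights follow by inverting $-\Delta+\omega_1$ and $-\Delta+2\omega_2-\omega_1$ on the remaining, exponentially decaying terms.

Finally, $L$ has a solution of size $r^m$ at $0$ which grows like $r^{-1/2}e^{r/\lambda_1}$ at infinity, and a solution of size $r^{-m}$ at $0$ which decays like $r^{-1/2}e^{-r/\lambda_1}$. So its Green function is $O((r_</r_>)^m)$, and
\[
r^m|f(r)|\lesssim\int|x|^mq_2^2\,|2q_1+2f+g|\,dx=O(t^{-2+}).
\]
The corresponding bound for $W_2$ follows from its exponential decay.
\end{proof}

Our profile is $P=U_1+U_2+W$. By \eqref{conj} and \eqref{fg},
\begin{equation}\label{Peq}
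(i\partial_t+\Delta)P+|P|^2P=\sum_j\omega_j\calT_j\calM_j\Phi_j+\calR+O(t^{-1+})\Mod,
\end{equation}
where $\calR$ is the following function of $p$:
\[
\calR=|P|^2P-\sum_j|U_j|^2U_j-V_1^0W_1-V_2^0(U_1^0+W)-i\sum_j\frac{b_j}{\lambda_j}\partial_{\lambda_j}W .
\]
Expand the cube. Up to conjugation, the terms which remain are $U_1^2U_2$, $U_1^2W_2$, $U_1U_2W$, terms with two or three factors $W$, the last sum, and the difference between $V_1W_1+V_2(U_1+W)$ and its value at $b=0$. By \eqref{overlap} and \eqref{Wbound},
\begin{equation}\label{Rbound}
\calR,\ \partial_{\lambda_j}\calR=O(t^{-2+}),\qquad\partial_{b_j}\calR=O(t^{-1+}).
\end{equation}

\subsection{The ansatz II; discrete modes and radiation.}\label{decomp}

Write a solution as $u=P+\eps$, and put
\[
z_j=\Pi_j\calT_j^{-1}\eps,\qquad h=\eps-\calT_1z_1-\calT_2z_2 .
\]
We fix the six parameters by requiring that $z_j$ have no component along $i\Phi_j$, $\Lambda\Phi_j$, $i|y|^2\Phi_j$. Thus
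\begin{equation}\label{ortho}
z_j=\eta_j\Xi_j+z_j^s+z_j^u+z_j^c .
\end{equation}
Throughout this section we assume
\begin{equation}\label{standing}
p\in\calP_t,\qquad\|\eps\|_-=O(t^{-3/2+}).
\end{equation}
By \eqref{overlap}, the differential of the six conditions with respect to $(\gamma_j,\log\lambda_j,b_j)$ is a fixed invertible matrix up to $O(t^{-5/6+})$. So the implicit function theorem continues the decomposition as long as \eqref{standing} holds. The parameters are $C^1$ in time and continuous in the data.

Let
\[
\calB\eps=2|P|^2\eps+P^2\bar\eps-(V_1+V_2)\eps,\qquad\calN=2P|\eps|^2+\bar P\eps^2+|\eps|^2\eps .
\]
The coefficients of $\calB$ are of the types $U_2U_1$, $U_2W$, $U_1W$ and $W^2$, so they are $O(t^{-1+})$. Let $\calB_0$ be the part containing the first two types. By \eqref{Wbound}, the coefficients of $\calB-\calB_0$ are pointwise $e^{-|x|/4}O(t^{-2+})$. From \eqref{Peq},
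\begin{equation}\label{epseq}
(i\partial_t+\Delta+V_1+V_2)\eps=-\sum_j\omega_j\calT_j\calM_j\Phi_j-\calR-\calB\eps-\calN+O(t^{-1+})\Mod .
\end{equation}
Put $\Theta_jF=\lambda_j^2\Pi_j(i\calT_j^{-1}F)$. Its coordinates are of the form $\lambda_j^2(F,\calT_je)$ with $e\in\calZ_j$. Since $\Pi_j$ commutes with $\calA_j$, we obtain from \eqref{conj} and \eqref{overlap}
\begin{equation}\label{zeq}
\lambda_j^2\dot z_j=\calA_jz_j+i\calM_j\Phi_j+\Theta_j(\calR+\calB_0\eps+V_{j'}\eps)+O(t^{-3+})+O(t^{-5/6+})\Mod .
\end{equation}

The components $z_j^c$ are neither damped nor amplified. For them we must remove the terms
\[
S_j=(\Theta_j\calR)^c,\qquad B_2z=(\Theta_2\calB_0\calT_2z)^c\quad(z\in\calZ_2^c).
\]
We set $B_1=0$. These expressions depend on the phases only through $\gamma=\gamma_2-\gamma_1$, as trigonometric polynomials:
\[
S_j=\sum_{|k|\le4}S_{j,k}e^{ik\gamma},\qquad B_j=\sum_{k=\pm1}B_{j,k}e^{ik\gamma}.
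\]
There is no constant term in $B_2$, because $e^{-i\gamma_2}(U_1+W)$ contains only $e^{\pm i\gamma}$. With $\nu_j=\lambda_j^2(\omega_2-\omega_1)$, solve on the complexification of $\calZ_j^c$
\[
(\calA_j-ik\nu_j)s_{j,k}=S_{j,k},\qquad[\calA_j,H_{j,k}]-ik\nu_jH_{j,k}=B_{j,k}.
\]
The divisors have the form $a-k\nu_j$, with $a$ in a fixed finite set of real numbers. The case $k=0$ occurs only in the first equation, where $a\ne0$. For $k\ne0$ we use that $\nu_1\to\infty$ and $\nu_2=1-\lambda_2^2/\lambda_1^2$. Hence for large $t$ every divisor is $\gtrsim\lambda_2^2$ in modulus, {\it even if $a=k$}. By \eqref{Rbound} it follows that
\begin{equation}\label{nfbound}
s_{j,k},\ \partial_\lambda s_{j,k}=O(t^{-2+}),\qquad\partial_bs_{j,k},\ H_{j,k},\ \partial_\lambda H_{j,k},\ \partial_bH_{j,k}=O(t^{-1+}).
\end{equation}
The corrected variables are
\begin{equation}\label{tildez}
\tilde z_j=z_j^c+\sum_{|k|\le4}e^{ik\gamma}s_{j,k}+\sum_{k=\pm1}e^{ik\gamma}H_{j,k}z_j^c\in\calZ_j^c .
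\end{equation}

\subsection{Truncated conservation laws.}

Let $\chi=\chi_0(|x|/t^\delta)$, where $\chi_0$ is smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The operators
\[
N_j=\frac{-i\partial_\theta-m_{j'}}{m_j-m_{j'}}
\]
satisfy $N_jU_j=U_j$ and $N_jU_{j'}=0$. So mass and angular momentum together measure the mass of each vortex separately. Define
\[
M_j=(\chi N_ju,u)-\|\Phi_j\|^2,\qquad E=\int\chi\big(|\nabla u|^2-\tfrac12|u|^4\big),\qquad D=\int\chi\im(\bar u\,x\cdot\nabla u).
\]

\begin{lemma}\label{expand}
Under \eqref{ortho} and \eqref{standing}, with a continuous function $d_j(p)=O(t^{-2+})$,
\begin{align}
M_j&=c_j\eta_j+d_j(p)+O(t^{-5/2+}),\label{Mexp}\\
D&=-\tfrac12(c_1b_1+c_2b_2)+O(t^{-3/2+}),\label{Dexp}\\
E+\omega_1M_1+\omega_2M_2&=\tfrac14(c_1\omega_1b_1^2+c_2\omega_2b_2^2)-\calE+O(t^{-5/2+}).\label{Eexp}
\end{align}
\end{lemma}

\begin{proof}
The profile is $O(e^{-t^\delta/8})$ where $\chi\neq1$, and $\eps$ is $O(t^{-3/2+})$ in $H^2$ on the support of $\chi$. So the cutoff may be ignored in every term containing a factor of the profile.

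Put $d_j=(N_jP,P)-\|\Phi_j\|^2=2(U_j,W)+(N_jW,W)$. This is $O(t^{-2+})$ by \eqref{Wbound}, since $U_2$ and $W$ have different modes. The term of $M_j$ linear in $\eps$ is $2(U_j,\eps)+O(t^{-5/2+})$. As $i\Phi_j\in\calZ_j^0$, we have $2(U_j,\eps)=2\eta_j(\Phi_j,\Xi_j)=c_j\eta_j$. This proves \eqref{Mexp}.

The function $U_j$ contributes $-\frac12c_jb_j$ to $D$. Different modes do not interact in $D$, and real radial profiles contribute nothing. So the terms of $D(P)$ involving $W$ are $O(t^{-2+})$, and \eqref{Dexp} follows.

For \eqref{Eexp} let $N=\omega_1N_1+\omega_2N_2$ and
\[
\calF(u)=\int\big(|\nabla u|^2-\tfrac12|u|^4\big)+(Nu,u)-\sum_j\omega_j\|\Phi_j\|^2 .
\]
The operator $N$ acts on $U_1$, $U_2$, $W_1$, $W_2$ as $\omega_1$, $\omega_2$, $\omega_1$, $2\omega_2-\omega_1$. Each $\Phi_j$ has zero energy, so $\calF(U_1^0+U_2^0)=-2\int q_1^2q_2^2$. Now add $W$. Up to $O(t^{-3+})$, the linear term is $-2(V_2^0U_1^0,W)$, and by \eqref{fg} the quadratic term is $(V_2^0U_1^0,W)$. Since $(V_2^0U_1^0,W)=\int q_2^2q_1(2f+g)$, we find
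\[
\calF(P^0)=-\calE+O(t^{-3+}).
\]
Moreover $\calF'(P^0)=-2\calR^0=O(t^{-2+})$. Finally,
\[
u-P^0=-\frac i4\sum_jb_j\calT_j^0(|y|^2\Phi_j)+\eps+O(t^{-2+}).
\]
Taylor expansion at $P^0$ thus produces, up to $O(t^{-5/2+})$, only the terms
\[
\tfrac1{16}\omega_jb_j^2\big(L_-(r^2Q),r^2Q\big)=\tfrac14c_j\omega_jb_j^2 .\qedhere
\]
\end{proof}

\section{The topological step.}

\subsection{The a priori estimates.}

The quantities to be controlled through the choice of the data are the eight blocks of
\[
Y=\big(t^{9/4}M_1,\ t^{9/4}M_2,\ t^{9/4}E,\ t^{9/8}D,\ t^{3/2}\tilde z_1,\ t^{7/4}\tilde z_2,\ t^{19/10}z_1^u,\ t^{19/10}z_2^u\big).
\]
Let $|Y|$ be the maximum of their Euclidean norms. We consider the bounds
\begin{equation}\label{boot}
\begin{gathered}
p\in\calP_t,\qquad b_2\ge0,\qquad|\eta_j|,\ |z_j^s|,\ \|h\|_-\le t^{-19/10},\\
\|h\|+\|Jh\|\le1,\qquad\|J^2h\|\le t^{9/10},
\end{gathered}
\end{equation}
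and, at the initial time $t_0$,
\begin{equation}\label{init}
|\lambda_1-1|+|\lambda_2/\lambda_*-1|\le t_0^{-1},\qquad|z_j^s|\le t_0^{-2},\qquad\|\la x\ra^2h\|_{H^2}\le t_0^{-9/4}.
\end{equation}

\begin{theorem}\label{core}
Let $m$ be large, and then let $t_0$ be large. Let $u$ be a Schwartz solution in $X$ on $[t_0,t_1]$, decomposed as in Subsection \ref{decomp}. Assume \eqref{init}, and assume \eqref{boot} and $|Y|\le3$ on $[t_0,t_1]$. Then on this interval:

(a) all inequalities in \eqref{boot}, including those defining $\calP_t$, are strict;

(b) whenever a block of $Y$ has norm at least $1$, that norm has a strictly positive time derivative;

(c) with constants independent of $t_0,t_1$, and with $o(1)\to0$ as $t\to\infty$,
\begin{gather*}
|\dot\lambda_1|\lesssim t^{-1-2\delta},\qquad\dot\lambda_2=-(c_*+o(1))\lambda_2^m\lambda_1^{-m-1},\\
\|h\|_{L^\infty}\lesssim t^{-0.99},\qquad\|(i\partial_t+\Delta)h\|\lesssim t^{-3/2}.
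\end{gather*}
\end{theorem}

The proof is given in Section \ref{proofcore}.

\subsection{Deducing Theorem \ref{Main} from the a priori estimates.}

We first attach data to each prescribed value $Y_0$ of $Y(t_0)$ with $|Y_0|\le2$. Take $\lambda_1=1$, $\lambda_2=\lambda_*(t_0)$, $\gamma_j=0$. Drop the error terms in Lemma \ref{expand}, and insert the values of $M_j,E,D$ given by $Y_0$. Then \eqref{Dexp} and \eqref{Eexp} describe a line and an ellipse in the $(b_1,b_2)$-plane. Since $\calE\asymp t_0^{-2-2\delta}$, the point of the line with $b_2=0$ lies inside the ellipse. So there is exactly one solution with $b_2>0$. It is continuous in $Y_0$ and satisfies $|b_j|\lesssim t_0^{-1-2\delta}$. Next, \eqref{Mexp} determines $\eta_j=O(t_0^{-2+})$. We take $z_j^s=0$, and read off $z_j^u$ and $z_j^c$ from $Y_0$ and \eqref{tildez}.

By \eqref{overlap}, there are unique $e_j\in\calZ_j$ such that $\eps=\calT_1e_1+\calT_2e_2$ has these values of $z_j$, and $e_j-z_j=O(t_0^{-7/3+})$. So for $u(t_0)=P+\eps$ we have $h=O(t_0^{-7/3+})$. Hence \eqref{boot} and \eqref{init} hold strictly at $t_0$. Lemma \ref{expand} gives $|Y(t_0)-Y_0|<\frac12$ for large $t_0$.

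These data are smooth, and form a compact family for the norm $\|\la x\ra^2\cdot\|_{H^2}$. Multiply them by $\chi_0(|x|/R)$, with $R$ independent of $Y_0$. If $R$ is large enough, the new data have a decomposition for which all the strict inequalities above remain true. We have obtained a continuous family of data in $C_c^\infty\cap X$.

By Theorem \ref{core}(a), the bounds \eqref{boot} persist as long as the solution exists and $|Y|\le3$. During that time $\|u-U_2\|_{L^4}\lesssim1$. Since $\|\Phi_2\|_{L^4}^4=2\|\nabla\Phi_2\|^2$, conservation of energy gives
\begin{equation}\label{grad}
\|\nabla u(t)\|^2=\tfrac12\|u(t)\|_{L^4}^4+\text{const}=(1+o(1))\lambda_2^{-2}\|\nabla\Phi_2\|^2+\text{const}.
\end{equation}
In particular the solution cannot cease to exist while $|Y|\le3$.

Suppose that for every $Y_0$ there is a first time $t_1(Y_0)\ge t_0$ at which $|Y|\ge1$. By Theorem \ref{core}(b), $|Y|>1$ immediately afterwards. So $t_1$ is continuous in $Y_0$. The map $Y_0\mapsto Y(t_1(Y_0))$ is then continuous on $\{|Y_0|\le2\}$ and has no zero. On the boundary $t_1=t_0$, so there the map is within $\frac12$ of the identity and has degree one. This is a contradiction. Hence for some $Y_0$ the solution is global and satisfies \eqref{boot} and $|Y|<1$ for all $t\ge t_0$.

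For this solution, Theorem \ref{core}(c) shows that $\lambda_1$ has a positive limit. So does $\frac d{dt}\lambda_2^{1-m}$, and hence so does $t^\delta\lambda_2$. Furthermore $e^{-it\Delta}h$ converges in $L^2$, while $W$, $\calT_jz_j$ and $U_j-U_j^0$ tend to zero in $L^2$. Together with \eqref{grad}, a time translation and a rescaling, this proves part (a) of Theorem \ref{Main}.

For part (b), apply \eqref{pc} with $T=1/t_0$ to the solution on $[t_0,\infty)$. Then $v(0)\in C_c^\infty$, and
\[
\|v(t)\|_{L^4}^4=(T-t)^{-2}\|u((T-t)^{-1})\|_{L^4}^4\sim C(T-t)^{-2-2\delta}.
\]
Conservation of the energy of $v$ gives the rate, since $1+\delta=\frac m{m-1}$.\qed

\section{The proof of the a priori estimates, Theorem \ref{core}.}\label{proofcore}

No constant below depends on $t_0$ or $t_1$. The assumptions, \eqref{nfbound} and \eqref{tildez} give
\begin{equation}\label{zsize}
|z_1|\lesssim t^{-3/2},\qquad|z_2|\lesssim t^{-7/4}.
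\end{equation}
In particular \eqref{standing} holds.

\subsection{Estimating the modulation equations.}

Since $|M_j|\le3t^{-9/4}$, \eqref{Mexp} gives $\eta_j=O(t^{-2+})$. This improves the bound on $\eta_j$. By \eqref{overlap} and \eqref{Rbound}, the term containing $\Theta_j$ in \eqref{zeq} is $O(t^{-2+})$. Take the components of \eqref{zeq} along $i\Phi_j$, $\Lambda\Phi_j$ and $i|y|^2\Phi_j$, which vanish on the left side. As $\calA_j\Xi_j=-i|y|^2\Phi_j$, we get $\Mod\le O(t^{-2+})+O(t^{-5/6+})\Mod$. Therefore
\begin{equation}\label{mod}
\Mod=O(t^{-2+}),\qquad\lambda_j^2\dot z_j-\calA_jz_j=O(t^{-2+}).
\end{equation}
In particular,
\begin{equation}\label{slow}
\dot\lambda_j=O(t^{-1+}),\qquad\dot b_j=O(t^{-2+}),\qquad\dot\gamma_j-\omega_j=O(t^{-2+}).
\end{equation}
By Proposition \ref{disc}(a), $\lambda_j^2\frac d{dt}|z_j^s|\le-\mu|z_j^s|+O(t^{-2+})$ wherever $z_j^s\ne0$. With \eqref{init} this gives $z_j^s=O(t^{-2+})$, which improves the bound on $z_j^s$.

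Now subtract from \eqref{epseq} the identities
\[
(i\partial_t+\Delta+V_j)\calT_jz_j=\omega_j\calT_j\big(i(\lambda_j^2\dot z_j-\calA_jz_j)+\calM_jz_j\big).
\]
Their right sides are $O(t^{-2+})$ by \eqref{mod}. The terms $V_{j'}\calT_jz_j$ are $O(t^{-7/3+})$ by \eqref{overlap}. Also $\|\calB\eps\|_+=O(t^{-5/2+})$. Every monomial of $\calN-|h|^2h$ has a factor $P$ or $\calT_jz_j$, so $\|\calN-|h|^2h\|_+=O(t^{-3+})$. With $V=V_1+V_2$ we arrive at
\begin{equation}\label{heq}
(i\partial_t+\Delta)h=-Vh-|h|^2h-F,\qquad\|F\|_+=O(t^{-2+}).
\end{equation}
By the definition of $h$ and \eqref{overlap},
\begin{equation}\label{hortho}
\Pi_j\calT_j^{-1}h=-\Pi_j\calT_j^{-1}\calT_{j'}z_{j'}=O(t^{-7/3+}).
\end{equation}

\subsection{Recovering the weighted norms.}

The function $w(y)=t\,e^{-it|y|^2/4}h(t,ty)$ satisfies $\|\nabla^kw\|=2^{-k}\|J^kh\|$. Interpolation and the embedding $H^{1.01}\subset L^\infty$ give $\|h\|_{L^\infty}\lesssim t^{-0.99}$. Using $\|\nabla w\|_{L^4}^2\lesssim\|w\|_{L^\infty}\|\nabla^2w\|$, we obtain
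\begin{equation}\label{cubic}
\|J^k(|h|^2h)\|\lesssim\|h\|_{L^\infty}^2\|J^kh\|\lesssim t^{-1.08},\qquad k=0,1,2 .
\end{equation}
The other terms in \eqref{heq} are localized:
\[
\|J^k(Vh+F)\|_{L^{4/3}\cap L^2}\lesssim t^k\|Vh+F\|_+=O(t^{k-19/10+}).
\]
This proves the claims on $h$ in Theorem \ref{core}(c). The operator $J$ commutes with $i\partial_t+\Delta$. We apply the Strichartz estimate, placing the cubic term in $L^1_tL^2_x$ and the others in $L^{4/3}_{t,x}$. Since $\|J^kh(t_0)\|\lesssim t_0^{-1/4}$, we find
\[
\|h\|+\|Jh\|\lesssim t_0^{-0.08},\qquad\|J^2h\|=O(t^{17/20+}).
\]
Both bounds improve \eqref{boot}.

\subsection{Recovering the local decay.}

Duhamel's formula for \eqref{heq} reads
\begin{equation}\label{duhamel}
h=G+i\calD(Vh),\qquad G=e^{i(t-t_0)\Delta}h(t_0)+i\calD(|h|^2h)+i\calD F .
\end{equation}
By \eqref{init} and \eqref{cubic}, $J^2$ applied to the first two terms of $G$ is bounded in $L^2$. We use \eqref{rellich} for these terms and \eqref{kernel} for the third. This gives $\|G\|_-=O(t^{-2+})$.

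Fix $t\in[t_0,t_1]$. We freeze the parameters on a short window ending at $t$. Let
\[
L=t^{1/10},\qquad I=[\max(t_0,t-L),t],\qquad\varphi(t')=\Big(1-\frac{t-t'}L\Big)_+,\qquad\tilde h=\varphi h .
\]
Define $\calT_j^\flat(t')$ and $V_j^\flat(t')$ with the scale $\lambda_j=\lambda_j(t)$, the phase $\gamma_j(t)+\omega_j(t)(t'-t)$, and $b_j=0$. By \eqref{slow}, on $I$ these parameters differ from the true ones by $L^2O(t^{-1+})=O(t^{-4/5+})$. Moreover, by \eqref{kernel}, for $t'\in I$,
\[
\|[\varphi,\calD](Vh)(t')\|_-\lesssim\int_{t_0}^{t'}\frac{t'-t''}{L}\la t'-t''\ra^{-10}\|Vh(t'')\|_+\,dt''=O(t^{-2+}).
\]
So \eqref{duhamel} and \eqref{hortho} give, on $I$,
\begin{equation}\label{frozen}
\tilde h=\tilde G+i\calD(V_1^\flat\tilde h+V_2^\flat\tilde h),\qquad\|\tilde G\|_-+|\Pi_j(\calT_j^\flat)^{-1}\tilde h|=O(t^{-2+}).
\end{equation}

Let $X_j=\|\varrho_{\lambda_j}\tilde h\|_{L^2(I\times\R^2)}$. The wave arriving at the $j$-th vortex is
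\[
g_j=\tilde G+i\calD(V_{j'}^\flat\tilde h).
\]
Since $|V_{j'}^\flat\tilde h|\lesssim\varrho_{\lambda_{j'}}^2|\tilde h|$ and $\varrho_{\lambda_1}\asymp\varrho$, the estimate \eqref{cross} yields
\[
\|\varrho_{\lambda_j}g_j\|_{L^2(I\times\R^2)}\le C\lambda_2^{1/2}X_{j'}+L^{1/2}O(t^{-2+}).
\]
The difference $f_j=\tilde h-g_j=i\calD(V_j^\flat\tilde h)$ vanishes at the left end of $I$ and solves
\[
(i\partial_t+\Delta+V_j^\flat)f_j=-V_j^\flat g_j .
\]
Conjugate by $\calT_j^\flat$ and use the time $s=\omega_jt'$. The operator becomes $i\partial_s-\calL_j$, and the norm $\|\varrho_{\lambda_j}\cdot\|_{L^2_{t,x}}$ becomes $\|\varrho\,\cdot\|_{L^2_{s,y}}$. So Proposition \ref{disc}(c) applies with a constant independent of $\lambda_j$. The discrete part of $f_j$ is bounded by those of $g_j$ and $\tilde h$, and the latter is controlled by \eqref{frozen}. We conclude that
\[
X_j\le C\lambda_2^{1/2}X_{j'}+L^{1/2}O(t^{-2+}),\qquad j=1,2 .
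\]
For large $t_0$ it follows that $X_1+X_2=O(t^{-39/20+})$.

Insert this in \eqref{frozen} and apply \eqref{smooth} twice. Each application gains a derivative and loses a fixed power of $\lambda_2$. Hence $\|\varrho\tilde h\|_{L^2(I;H^2)}=O(t^{-39/20+})$. Finally, evaluate \eqref{frozen} at time $t$, where $\tilde h=h$. By \eqref{kernel} and the Cauchy--Schwarz inequality,
\[
\|h(t)\|_-=O(t^{-39/20+}).
\]
This improves \eqref{boot}.

\subsection{Determining the scales.}

By \eqref{Dexp} and $|Y|\le3$ we have $|b_1|\lesssim b_2+t^{-9/8}$. The left side of \eqref{Eexp} is $O(t^{-9/4+})$, while $\calE\asymp t^{-2-2\delta}$ by \eqref{interaction}. As $\omega_2\to\infty$, we obtain $\frac14c_2\omega_2b_2^2=(1+o(1))\calE$. Since $b_2\ge0$, this means
\[
b_2=(c_*+o(1))(\lambda_2/\lambda_1)^{m+1}\asymp t^{-1-2\delta},\qquad|b_1|\lesssim t^{-1-2\delta}.
\]
These bounds improve those on $b_j$. By \eqref{mod}, $\dot\lambda_j=-b_j/\lambda_j+O(t^{-2+})$, which gives the claims on $\dot\lambda_j$ in Theorem \ref{core}(c). Integrating from \eqref{init}, we find $\lambda_1=1+o(1)$, uniformly in $t$ as $t_0\to\infty$. Then
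\[
\frac d{dt}\lambda_2^{1-m}=(m-1)(c_*+o(1)),\qquad\text{whence}\quad\lambda_2=(1+o(1))\lambda_* .
\]
Parts (a) and (c) of Theorem \ref{core} are proved.

\subsection{Establishing the exit property.}

On the annulus $t^\delta\le|x|\le2t^\delta$ the profile is exponentially small. There $\calT_jz_j$ is $O(t^{-7/3+})$ in $H^2$ by Proposition \ref{disc}(b), and $h$ is $O(t^{-19/10+})$. So $u$ is $O(t^{-19/10+})$ in $H^2$ of the annulus. The local conservation laws are
\begin{gather*}
\partial_t|u|^2=-2\nabla\cdot\im(\bar u\nabla u),\qquad\partial_t\big(|\nabla u|^2-\tfrac12|u|^4\big)=2\nabla\cdot\re(\partial_t\bar u\,\nabla u),\\
\partial_t\im(\bar u\,\partial_ku)=-2\sum_l\partial_l\re(\partial_l\bar u\,\partial_ku)+\tfrac12\partial_k(\Delta|u|^2+|u|^4).
\end{gather*}
When we differentiate $M_j$, $E$ and $D$, every term with a derivative of $\chi$ is supported in the annulus and is at least quadratic in $u$. Hence
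\[
\dot M_j,\quad\dot E,\quad\dot D-2E\ =\ O(t^{-19/5+}).
\]
In particular $|\dot D|\lesssim t^{-9/4}$.

Next take the component of \eqref{zeq} in $\calZ_j^c$, and insert $\eps=\calT_1z_1+\calT_2z_2+h$. For $j=2$, \eqref{overlap} and \eqref{zsize} give
\[
\Theta_2V_1\eps=O(t^{-7/2+}),\qquad\Theta_2\calB_0h=O(t^{-29/10+}),\qquad\Theta_2\calB_0\calT_1z_1=O(t^{-1-\frac56-\frac32+}).
\]
For $j=1$, the coefficients of both $V_2$ and $\calB_0$ contain a factor $U_2$. On its scale each element of $\calT_1\calZ_1$ gains $t^{-5/6}$. Thus
\[
\Theta_1(V_2+\calB_0)\eps=O(t^{-5/6+})\big(|z_2|+\|h\|_-+t^{-5/6}|z_1|\big)=O(t^{-31/12+}).
\]
Taking \eqref{mod} into account, we arrive at
\[
\lambda_j^2\dot z_j^c=\calA_jz_j^c+S_j+B_jz_j^c+O(t^{-a_j+}),\qquad a_1=\tfrac{31}{12},\quad a_2=\tfrac{17}6 .
\]
Differentiate \eqref{tildez}. The equations defining $s_{j,k}$ and $H_{j,k}$ cancel $S_j+B_jz_j^c$. By \eqref{nfbound} and \eqref{slow}, all other new terms are $O(t^{-3+})$. Therefore $\lambda_j^2\frac d{dt}\tilde z_j=\calA_j\tilde z_j+O(t^{-a_j+})$. Since $\calA_j$ is skew on $\calZ_j^c$, wherever $\tilde z_j\neq0$ we have
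\[
\frac d{dt}|\tilde z_1|=O(t^{-31/12+})=o(t^{-5/2}),\qquad\frac d{dt}|\tilde z_2|=O(t^{-17/6+})=o(t^{-11/4}).
\]

We have shown that each of the first six blocks of $Y$ has the form $t^aZ$, with $a>0$ and $\frac d{dt}|Z|=o(t^{-a-1})$. If $t^a|Z|\ge1$, then
\[
\frac d{dt}\big(t^a|Z|\big)\ge\frac{a-o(1)}t>0 .
\]
For the last two blocks, \eqref{mod} gives $\lambda_j^2\frac d{dt}|z_j^u|\ge\mu|z_j^u|-O(t^{-2+})$, and this is positive when $|z_j^u|\ge t^{-19/10}$. This proves part (b), and completes the proof of Theorem \ref{core}.\qed

\end{document}
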